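# Flow Shop Scheduling Has No Constant-Factor Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the flow shop problem, in which every job passes through the same sequence of machines and the goal is to minimize the makespan. Whether it admits a constant-factor approximation is a long-standing open question. Super-constant lower bounds were known only when jobs may skip machines, and the best bound for the standard model was 5/4. We show that the problem is NP-hard to approximate within every constant, even if all processing times are positive. Unless NP has algorithms with running time $n^{O(\log\log n)}$, we also rule out a factor $(\log N)^\gamma$, where $N$ is the number of operations and $\gamma>0$ is a constant.

We then consider the trivial lower bound $\mathit{lb}$, the maximum of all job lengths and machine loads. We prove hardness within a factor $\Omega(\log \mathit{lb}/\log\log \mathit{lb})$, while the optimum is always within a factor $O(\log \mathit{lb}\cdot\log\log \mathit{lb})$ of $\mathit{lb}$. Our hardness results also hold for the sum of completion times. The reduction forces a flow shop to work in supersteps, as in the Bulk Synchronous Parallel (BSP) model.

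## 1 Introduction

Production lines and computing pipelines often have the same shape: a sequence of machines, and a collection of jobs that must go through all of them in order. Finding the shortest schedule for such a system is the flow shop problem, which goes back to the work of Johnson in 1954 [11].

However, its approximability is poorly understood when the number of machines is part of the input. The best algorithms lose a polylogarithmic factor, whereas the best lower bound is 5/4 [22]. In their list of ten open problems in scheduling, Schuurman and Woeginger [19] ask for a constant-factor approximation or a stronger lower bound.

The main progress is due to Mastrolilli and Svensson [13], who proved almost logarithmic hardness for flow shops *with jumps*, where a job may bypass the machines it does not need. Their reduction uses jumps to choose which pairs of jobs can obstruct each other. In a standard flow shop this choice is not available, since every job meets every machine. To our knowledge, the question has remained open in this case.

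Our goal is to settle it. Our approach has parallels in the analysis of BSP scheduling by Papp, Anegg and Yzelman [16]. They observe that when communication needs a synchronization barrier, one long task can hold up many short ones. They also prove inapproximability by connecting gadgets in series and converting every good schedule into one with a clean superstep structure. A flow shop has barriers of its own: a job can rush through a block of machines only if it catches each of them between two operations. We use these barriers to build our reduction. Our contributions are as follows:

(i) We show that no polynomial-time algorithm approximates the flow shop problem within a constant factor, unless P = NP.

(ii) We rule out a factor $(\log N)^\gamma$ under a slightly stronger assumption.

(iii) We determine the hardness of estimating the optimum as a function of $\mathit{lb}$, up to a factor $O((\log\log \mathit{lb})^2)$.

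(iv) We introduce a problem of planning supersteps, prove that it is hard, and show that flow shops can simulate it.

The technical work lies in point (iv), from which the hardness results follow.

## 2 Related work

The flow shop problem is polynomially solvable on two machines [11] and strongly NP-hard on three [6]. It has an approximation scheme for any fixed number of machines [9]. For arbitrarily many machines, the makespan is hard to approximate below 5/4 [22], and the sum of completion times is APX-hard [10].

The general algorithms come from job shop scheduling [20, 7]. A job shop is *acyclic* if each job uses each machine at most once. Acyclic job shops have schedules of length $O(\mathit{lb})$ if all operations have unit length [12], and of length $O(\mathit{lb}\log \mathit{lb}\log\log \mathit{lb})$ in general [5]. A ratio of $O(\log^{1+\varepsilon}\mathit{lb})$ is achievable in polynomial time [1].

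The closest work to ours is that of Feige and Scheideler [5] and of Mastrolilli and Svensson [13]. The former showed that jobs with very different operation lengths obstruct each other. The latter used this to build flow shops with optimum $\Omega(\mathit{lb}\log \mathit{lb}/\log\log \mathit{lb})$. They also proved hardness within $(\log \mathit{lb})^{1-\varepsilon}$ for acyclic job shops and for flow shops with jumps, unless NP has quasi-polynomial Las Vegas algorithms. We take the geometric scale of operation lengths from these papers, and Lemma 11 adapts their obstruction argument.

Other variants require a common job order on all machines [15] or forbid waiting between machines [14]. There are also recent hardness results for dedicated machines with arbitrary precedence constraints [2, 8]. Neither line of work gives lower bounds for the standard flow shop.

The BSP model is due to Valiant [21]. From its analysis in [16] we take the analogy with barriers described above, but we use none of the theorems there. Our starting instances are those of Feige, Halldórsson, Kortsarz and Srinivasan [4], who exploited the symmetry of 3-colourings under parallel repetition. Hashing labels to a small alphabet is in the spirit of the partition systems used for set cover [3].

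## 3 Models and definitions

We write $[k]=\{1,\dots,k\}$, and all logarithms have base 2.

**The flow shop model.** There are $m$ machines and $n$ jobs. Job $j$ has one operation on each machine $i$, of integer length $p_{ij}\ge0$. The number of operations is $N=nm$.

**Formal definition.** A *schedule* assigns a start time $t_{ij}\ge0$ to every operation, subject to two conditions:

(i) Each job visits the machines in order: $t_{i+1,j}\ge t_{ij}+p_{ij}$.

(ii) Operations on a machine do not overlap: for $j\ne j'$, we have $t_{ij}+p_{ij}\le t_{ij'}$ or $t_{ij'}+p_{ij'}\le t_{ij}$.

Jobs may wait between machines and overtake each other. Condition (ii) also applies to operations of length zero, so these cannot take place in the interior of another operation on the same machine.

**Cost function.** Job $j$ completes at time $C_j=t_{mj}+p_{mj}$. The *makespan* is $C_{\max}=\max_j C_j$, and its minimum is denoted by OPT. We also consider $C_{\mathrm{avg}}=\frac1n\sum_jC_j$, which is at most $C_{\max}$. The trivial lower bound on OPT is
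$$\mathit{lb}=\max\Big(\max_j\sum_i p_{ij},\ \max_i\sum_j p_{ij}\Big).$$

**As a scheduling problem.**

**Definition 1.** The *flow shop problem*, denoted $F\|C_{\max}$, asks for a schedule of minimum makespan. The problem $F\|\sum C_j$ asks for a schedule of minimum $C_{\mathrm{avg}}$.

## 4 Comparison to other models

### 4.1 Variants of the problem

In a flow shop *with jumps*, operations of length zero are deleted. In a *preemptive* schedule, operations may be interrupted and resumed. Table 1 places our results next to the earlier ones.

| Model | Earlier hardness | This paper |
|---|---|---|
| Flow shop with jumps | $(\log \mathit{lb})^{1-\varepsilon}$ [13] | |
| Flow shop, makespan | $5/4$ [22] | every constant; $(\log N)^\gamma$ |
| Flow shop, $\sum C_j$ | APX-hard [10] | every constant; $(\log N)^\gamma$ |

*Table 1. Hardness of approximation. The logarithmic bounds need stronger assumptions than P ≠ NP.*

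### 4.2 Optimum costs and further properties

Feige and Scheideler [5] proved that every acyclic job shop with positive integer lengths has a preemptive schedule of makespan $O(\mathit{lb}\log\log \mathit{lb})$. The following routine conversion shows that their non-preemptive bound also holds when operations of length zero are present.

**Proposition 2.** *If an instance has a preemptive schedule with jumps of makespan $T\ge1$, then $\mathrm{OPT}\le7T(1+\log T)$. Hence $\mathrm{OPT}=O(\mathit{lb}\log \mathit{lb}\log\log \mathit{lb})$.*

Operations of length zero can also be removed from a reduction. Given an instance $I$, let $I^+$ have the lengths $N\cdot p_{ij}+1$.

**Proposition 3.** *We have $\mathrm{OPT}(I^+)\le N(\mathrm{OPT}(I)+1)$. Every schedule of $I^+$ yields a schedule of $I$ whose completion times are smaller by a factor of at least $N$.*

Both propositions are proved in Appendix A.

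## 5 Inapproximability

Our main result answers the question from the introduction.

**Theorem 4.** *For every constant $\alpha$, it is NP-hard to approximate $F\|C_{\max}$ within a factor $\alpha$. The same holds for $F\|\sum C_j$, and both claims hold even if all processing times are positive.*

With positive processing times, the result does not depend on any convention about operations of length zero. The factor can also grow with the instance.

**Theorem 5.** *There is a constant $\gamma>0$ such that neither problem has a polynomial-time $(\log N)^\gamma$-approximation, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. This also holds if all processing times are positive.*

The exponent $\gamma$ is small, and we do not determine its best value. In terms of $\mathit{lb}$, however, we almost match Proposition 2. The instances here contain operations of length zero.

**Theorem 6.** *There is a constant $c>0$ such that, for arbitrarily large constants $B$, it is NP-hard to distinguish the following cases on instances with $\mathit{lb}=B$:*

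- *some schedule has $C_{\max}\le4B$;*
- *every schedule has $C_{\mathrm{avg}}\ge c\cdot B\log B/\log\log B$.*

*Proof sketch.* We divide the machines into *stations*. At a station, each job has one of $q$ *classes*, which determines the length of its operations. Jobs of the same class can use a station together, while jobs of different classes obstruct each other. A station thus acts as a traffic light with $q$ phases.

We encode a graph so that a proper 3-colouring gives a setting of the lights under which each job waits only at its start. If the graph is far from 3-colourable, every setting slows the jobs down by a factor $\Omega(q)$ on average. The instance has $\log \mathit{lb}=O(q\log q)$, which gives Theorem 6. Theorems 4 and 5 follow by choosing $q$ suitably and applying Proposition 3. The full proofs are in Appendix D. ∎

## 6 The underlying problem: superstep planning

We now make the traffic lights precise.

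**Definition 7.** A *planning instance* has $\Lambda$ disjoint *layers* of stations, $q$ classes, and a nonempty family of *routes*. For each layer $\lambda\in[\Lambda]$, a route $R$ specifies a station $\sigma_\lambda(R)$ of that layer and a class $f_\lambda(R)\in[q]$.

An *$\ell$-plan* with $S$ supersteps assigns a list $\Pi(\sigma,s)\subseteq[q]$ of at most $\ell$ classes to each station $\sigma$ and superstep $s\in[S]$. Given supersteps $s_1,\dots,s_\Lambda\in[S]$ for a route $R$, layer $\lambda$ is *matched* if $f_\lambda(R)\in\Pi(\sigma_\lambda(R),s_\lambda)$.

- The plan *serves* $R$ if some sequence $s_1<\dots<s_\Lambda$ matches all layers.
- The plan *nearly serves* $R$ if some sequence $s_1\le\dots\le s_\Lambda$ matches at least $7\Lambda/8$ layers.

We call an instance *fast* if some 1-plan with $2\Lambda$ supersteps serves all routes. We call it *$\ell$-slow* if every $\ell$-plan with $\Lambda$ supersteps nearly serves fewer than half of the routes.

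A graph is *$\eta$-far* if every 3-colouring leaves at least an $\eta$ fraction of its edges monochromatic. Petrank [17] proved that, for some constant $\eta>0$, it is NP-hard to distinguish 3-colourable graphs from $\eta$-far ones. We fix this $\eta$.

**Lemma 8.** *Given a graph $G$ and an integer $\ell\ge2$, one can construct a planning instance in time $|G|^{O(\log\ell)}\cdot2^{\ell^{O(1)}}$ that is fast if $G$ is 3-colourable, and $\ell$-slow if $G$ is $\eta$-far. It has $q=2^{12}\ell$ classes, and $\Lambda=\ell^{O(1)}$ depends only on $\ell$.*

*Proof sketch.* Routes represent the locally valid answers in a repeated colouring game. If $G$ is 3-colourable, permuting the colours splits the routes into consistent groups, which move through the layers one behind the other. Conversely, a plan that nearly serves many routes must move many of them through the same layers at about the same time. Its lists then give a good strategy for the game. The details are in Appendix B. ∎

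**Lemma 9.** *Given a planning instance and an integer $A\ge2$, one can construct a flow shop instance with $\mathit{lb}=\Lambda(16A)^q$ such that:*

- *if the planning instance is fast, then $\mathrm{OPT}\le4\,\mathit{lb}$;*
- *if it is $16A$-slow, then every schedule has $C_{\mathrm{avg}}>A\cdot \mathit{lb}/64$.*

*The running time is polynomial in the size of the planning instance and in $(16A)^{A\Lambda q^2}$.*

*Proof sketch.* A plan gives a BSP-style schedule, where jobs work within supersteps and move between stations at the barriers. For the converse, different operation lengths are not enough: a schedule could let every class through a station at once, each in a thin moving stream.

To prevent this, we arrange the machines of a station along a deep tree. Each job works through the children of one node, and the jobs of a class use many different depths. We show that during most operations, the class of the job occupies the whole subtree of that node. Only one class can occupy a leaf at a time, so watching a single leaf yields a plan with short lists. The details are in Appendix C. ∎

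## A Proofs for Section 4

### A.1 Proof of Proposition 2

Suppose a positive operation first starts at time $a$ and completes at time $b$, so $b-a\ge1$. Let $2^k$ be the largest power of two that is at most $(b-a)/2$. Then $k\ge-1$ and $b-a<4\cdot2^k$. The interval $[a,b]$ contains a dyadic interval $J=[x2^k,(x+1)2^k]$ with $x$ an integer, and we assign the operation to $J$.

All operations assigned to $J$ are executed within distance $3|J|$ of $J$. Hence those on any one machine have total length at most $7|J|$. The intervals assigned to the operations of one job have disjoint interiors and appear in the correct order.

Create a superstep of length $7|J|$ for every dyadic $J\subseteq[0,T]$ with $1/2\le|J|\le T/2$, and order the supersteps by the left endpoints of their intervals. In each superstep, every machine runs its assigned operations consecutively. An operation of length zero takes place at the start of the superstep containing the next positive operation of its job, or at the very end if there is none.

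This schedule is valid. Each of the at most $1+\log T$ interval lengths contributes at most $7T$ to its makespan. The second claim follows because deleting the operations of length zero gives an acyclic job shop with the same $\mathit{lb}$. ∎

### A.2 Proof of Proposition 3

Take an optimal schedule of $I$, and sort the operations on each machine by start time and then by completion time. In this order, each operation ends no later than the next one starts.

Together with the order within each job, this defines a directed graph on the operations. It is acyclic, since every arc leads to a later machine or forward on the same machine. Every path has at most $N$ operations, of total length at most $\mathrm{OPT}(I)$ in $I$. Starting each operation of $I^+$ as early as this graph permits thus gives makespan at most $N\cdot\mathrm{OPT}(I)+N$.

For the second claim, divide all times in a schedule of $I^+$ by $N$. Then shorten each operation to its length in $I$, keeping its start time. Both validity conditions are preserved. ∎

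## B Hardness of superstep planning

This appendix proves Lemma 8.

### B.1 The colouring game

Consider the following two-prover game on $G=(V,E)$. The verifier picks a random edge and a random endpoint of it. The first prover colours the two ends of the edge with distinct colours from $[3]$, and the second prover colours the chosen endpoint. They win if they agree on that endpoint. If $G$ is $\eta$-far, they win with probability at most $1-\eta/2$.

The parallel repetition theorem [18] states that a two-prover game with value at most $1-\varepsilon$ has $k$-fold repeated value at most $2^{-\beta k}$, where $\beta>0$ depends only on $\varepsilon$ and the number of possible answers.

We view the repeated game as a constraint system. Its *left variables* are the tuples in $E^k$, with $K=6^k$ possible labels each. Its *right variables* are the tuples in $V^k$, with $3^k$ possible labels each. There is a constraint for each of the $M=(2|E|)^k$ choices of the verifier. It joins a left and a right variable, and allows exactly $K$ pairs of labels. The system has two properties.

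- **(P1)** If $G$ is 3-colourable, there are labellings $\varphi_1,\dots,\varphi_K$ such that every allowed pair of every constraint agrees with one of them.
- **(P2)** If $G$ is $\eta$-far, every labelling satisfies at most $2^{-\beta k}M$ constraints, for a constant $\beta>0$.

Property (P2) is parallel repetition. For (P1), fix a proper colouring and permute its colours independently in each of the $k$ coordinates. In one coordinate, the six permutations give an edge all six ordered pairs of distinct colours.

### B.2 Construction

Let $q=2^{12}\ell$ and $\theta=\ell/q=2^{-12}$. Put $d=4k+6$ and $\ell'=2^{28}d^2\ell$, where $k$ is the smallest positive integer satisfying
$$2^{\beta k}\ge32(\ell')^2. \tag{1}$$
Then $k=O(\log\ell)$ and $K=\ell^{O(1)}$. Moreover, $d$ is even and $2^d\ge64K$.

The instance has $K$ consecutive *rounds*. Each round consists of $d$ left layers followed by $d$ right layers, so $\Lambda=2dK$. A left layer has a station $(u,h)$ for every left variable $u$ and every function $h$ from left labels to $[q]$. Right layers are defined in the same way with right variables and labels.

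There is one route for every choice of:

- a constraint, with variables $u$ and $v$;
- an allowed pair $(a,b)$ of this constraint;
- functions $h_1,\dots,h_d$ on left labels and $h'_1,\dots,h'_d$ on right labels, all with values in $[q]$.

In the $i$-th left layer of every round, this route uses station $(u,h_i)$ with class $h_i(a)$. In the $i$-th right layer, it uses station $(v,h'_i)$ with class $h'_i(b)$. There are at most $MKq^{2dK}$ routes, and the construction takes the claimed time.

### B.3 Colourable graphs

Use the labellings of (P1). For $g\in[K]$, give station $(x,h)$ of layer $\lambda$ the list $\{h(\varphi_g(x))\}$ in superstep $\lambda+g-1$. Leave all other lists empty.

A route whose pair agrees with $\varphi_g$ is served by $s_\lambda=\lambda+g-1$. The plan uses $\Lambda+K-1\le2\Lambda$ supersteps, so the instance is fast.

### B.4 Graphs that are far from colourable

Let $G$ be $\eta$-far, and suppose that an $\ell$-plan with $\Lambda$ supersteps nearly serves at least half of the routes. Fix a witnessing sequence of supersteps for each such route.

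**Choosing a round and an interval.** Call a round *good* for such a route if at most $d/2$ of its layers are unmatched, and the supersteps of its first and last layer differ by at most $8d$.

The route has at most $\Lambda/8=dK/4$ unmatched layers, so fewer than $K/2$ rounds violate the first condition. The differences sum to less than $\Lambda=2dK$, so fewer than $K/4$ rounds violate the second. Hence at least $K/4$ rounds are good.

The supersteps of a good round lie in one of the intervals $\{8dt+1,\dots,8dt+16d\}$ with $0\le t<K$. There are $K^2$ pairs of a round and an interval. By averaging, we can fix a round and an interval $J$ such that, for at least a $1/(8K)$ fraction of all routes, this round is good and its supersteps lie in $J$. We call these routes *captured*.

**Popular labels.** Call a label $a$ of a left variable $u$ *popular* if, for some left layer of the fixed round and some $s\in J$,
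$$\Pr_h\big[h(a)\in\Pi((u,h),s)\big]\ge2\theta. \tag{2}$$
Here $h$ is a uniformly random function, and $(u,h)$ is the station in that layer. Popular labels of right variables are defined in the same way.

**Lemma 10.** *Every variable has at most $\ell'$ popular labels.*

*Proof.* Fix the variable $u$, the layer and $s$, and suppose that $y$ labels satisfy (2). Let $n_f$ be the number of these labels that $h$ maps to $f$. By Cauchy–Schwarz,
$$\sum_{f\in\Pi((u,h),s)}n_f\ \le\ \frac{\ell y}{q}+\sqrt{\ell\sum_{f\in[q]}\Big(n_f-\frac yq\Big)^2}.$$
The left side has expectation at least $2\theta y$. Each $n_f$ has mean $y/q$ and variance at most $y/q$, so the right side has expectation at most $\theta y+\sqrt{\ell y}$. Hence $y\le\ell/\theta^2=2^{24}\ell$. There are $16d^2$ choices of the layer and $s$. ∎

**Routes with two popular labels.** Give every variable a uniformly random popular label, independently, or an arbitrary label if it has none. Each allowed pair of two popular labels is selected with probability at least $(\ell')^{-2}$. For a fixed constraint, these events are disjoint.

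By (P2) and (1), there are therefore at most $(\ell')^2\,2^{-\beta k}M\le M/32$ such pairs over all constraints. The total number of allowed pairs is $KM$, and each has the same number of routes. Hence routes with two popular labels form at most a $1/(32K)$ fraction of all routes.

**Routes with an unpopular label.** Fix a constraint and a pair $(a,b)$ with $a$ unpopular, and choose the functions of the route at random. If the route is captured, some $d/2$ left layers of the round are matched by a nondecreasing sequence of supersteps in $J$.

There are at most $2^d$ choices of these layers, and at most
$$\binom{16d+d/2}{d/2}\le(33e)^{d/2}\le90^{d/2}$$
choices of the sequence. The functions $h_i$ are independent, so each fixed choice succeeds with probability at most $(2\theta)^{d/2}$. The route is thus captured with probability at most
$$(4\cdot90\cdot2\theta)^{d/2}\le4^{-d/2}\le\frac1{64K}.$$
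The same bound holds if $b$ is unpopular.

Altogether, the fraction of captured routes is at most $\frac1{32K}+\frac2{64K}<\frac1{8K}$. This is a contradiction, so the instance is $\ell$-slow. ∎

## C From planning to flow shops

This appendix proves Lemma 9.

### C.1 Construction

**Choice of parameters.** Let
$$r_f=(16A)^f\quad(f\in[q]),\qquad T=A\Lambda,\qquad D=256\,T.$$
Operations of class $f$ will have length $1/r_f$. We use these fractional lengths throughout the analysis, and multiply them by $r_q$ at the end to obtain integers.

**The tree.** Take a rooted ordered tree with $qD$ levels below the root. The top $D$ levels belong to class $q$, the next $D$ levels to class $q-1$, and so on down to class 1. A node whose children lie on a level of class $f$ has exactly $r_f$ children. We count a node among its own ancestors.

For a leaf $z$, a class $f$ and $\delta\in[D]$, let $w(z,f,\delta)$ be the ancestor of $z$ on the $\delta$-th level of class $f$. Let $\nu(z,f,\delta)$ be its parent. Every station has its own copy of this tree.

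**Jobs and machines.** There is a job $(R,z,\delta,y)$ for every route $R$, leaf $z$, index $\delta\in[D]$ and $y\in\{0,\dots,r_q-1\}$.

Consider a layer $\lambda$ and a route $R$, and write $f=f_\lambda(R)$. The jobs of $R$ that share $z$, $\delta$ and $\lfloor y/r_f\rfloor$ form a *bundle* of $r_f$ jobs in this layer. The bundle has $r_f$ machines of its own, one located at each child of $\nu(z,f,\delta)$ in the tree of station $\sigma_\lambda(R)$. On each of these machines, the jobs of the bundle have length $1/r_f$, and all other jobs have length zero.

The machines are ordered first by layer, then by station, and then by the preorder of their nodes. Machines at the same node are ordered arbitrarily.

The $r_f$ positive operations of a job in one layer form a *visit*. Every visit has total length 1, and every machine has load 1. Thus $\mathit{lb}=\Lambda$ before scaling, and $\mathit{lb}=\Lambda r_q$ after it. The tree has at most $r_q^{qD}=(16A)^{256A\Lambda q^2}$ leaves, and $m=\Lambda n$. This gives the claimed running time.

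### C.2 Converting a plan to a schedule

Suppose a 1-plan with $2\Lambda$ supersteps serves all routes, and fix a sequence $s_1<\dots<s_\Lambda$ for each route. Superstep $s$ occupies the time interval $[2(s-1),2s]$.

Consider the visit of job $(R,z,\delta,y)$ in layer $\lambda$, and let $f=f_\lambda(R)$. For $x=0,\dots,r_f-1$, start operation number $x$ of the visit at time
$$2(s_\lambda-1)+\frac{(y\bmod r_f)+x}{r_f}.$$
The visit ends within superstep $s_\lambda$. The jobs of a bundle have different values of $y\bmod r_f$, so positive operations on the same machine do not overlap.

It remains to place the operations of length zero.

- Those between two consecutive operations of a visit take place when the first of the two ends. Their machines belong to the same station, which runs only class $f$ in this superstep. All its positive operations in this superstep start and end at consecutive multiples of $1/r_f$, so none is interrupted.
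- Those before the visit in layer $\lambda$, and after the previous visit if there is one, take place at time $2(s_\lambda-1)$. Those after the last visit take place at time $2s_\Lambda$. No positive operation has such a time in its interior.

The schedule is valid, and its makespan is at most $4\Lambda=4\,\mathit{lb}$.

### C.3 First observations

Now fix any schedule with $C_{\mathrm{avg}}\le A\Lambda/64$. We will find a $16A$-plan with $\Lambda$ supersteps that nearly serves at least half of the routes. This proves the second claim of Lemma 9.

**Prompt operations.** A positive operation of class $f$ is *prompt* if it is not the last of its visit, and the next operation of the visit starts at most $4A/r_f$ after its own start. The *core* of a positive operation is the open middle half of its time interval, which has length $1/(2r_f)$.

The *duration* of a visit is the time from the start of its first operation to the end of its last. Consider a visit of duration at most $A$. Fewer than $r_f/4$ of the gaps between its consecutive start times exceed $4A/r_f$. Since $r_f\ge4$, at least $r_f/2$ of its operations are prompt. Hence
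$$\text{the cores of its prompt operations have total length at least }1/4. \tag{3}$$

**Occupied leaves.** Fix a station. A leaf $z$ is *$f$-occupied* at time $t$ if $t$ lies in the core of a prompt operation of class $f$ whose machine is located at an ancestor of $z$ in this station.

**Lemma 11.** *At any station and time, a leaf is occupied by at most one class.*

*Proof.* Suppose $z$ is occupied at time $t$ through an operation $O$ of class $f$ at node $w$, and through an operation $O'$ of class $f'>f$ at node $w'$. Both nodes are ancestors of $z$, and the levels of class $f'$ lie above those of class $f$. So $w$ is a proper descendant of $w'$.

The operation following $O'$ in its visit is located at the next sibling of $w'$. In preorder, the machine of $O$ lies between the machines of these two operations. The job of $O'$ therefore has an operation of length zero on the machine of $O$, at some time $t'$ between them.

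Since $O'$ is prompt, both $t$ and $t'$ lie in the interval of length $4A/r_{f'}$ that begins at the start of $O'$. Hence
$$|t-t'|\le\frac{4A}{r_{f'}}\le\frac1{4r_f}.$$
As $t$ is in the core of $O$, the time $t'$ is in the interior of $O$. This violates condition (ii) of a schedule. ∎

**Topmost nodes.** A node is *$f$-full* at time $t$ if all leaves of its subtree are $f$-occupied. A non-root node is *$f$-topmost* if it is $f$-full and its parent is not. The children of a full node are full, so at any time a leaf has at most one $f$-topmost ancestor. These nodes play the role of the maximal cubes in a Calderón–Zygmund decomposition.

The *exposure* of a visit of class $f$ is the measure of the times $t\in[0,T]$ that lie in the core of one of its prompt operations, while the node of that operation is $f$-topmost.

**Lemma 12.** *In every layer, the visit of a uniformly random job has expected exposure at most $T/D$.*

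*Proof.* Condition on the route, which determines the station and the class $f$. For a node $w$ of this station, let $\mu(w)$ be the measure of the times in $[0,T]$ at which $w$ is $f$-topmost.

Consider a bundle whose machines are located at the children of $\nu$. Each machine runs one operation at a time, so the exposures of the $r_f$ visits of the bundle sum to at most
$$\sum_{w\text{ child of }\nu}\mu(w).$$
Their average is thus at most the average of $\mu$ over the $r_f$ children of $\nu$.

For a uniformly random leaf $z$ and fixed $\delta$, a uniformly random child of $\nu(z,f,\delta)$ has the same distribution as $w(z,f,\delta)$. The expected exposure is therefore at most
$$\mathbb E_z\Big[\frac1D\sum_{\delta=1}^D\mu\big(w(z,f,\delta)\big)\Big].$$
At any time, at most one of the $D$ nodes in this sum is $f$-topmost. Hence the sum is at most $T$ for every $z$. ∎

### C.4 Converting a schedule to a plan

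**One plan for each leaf.** For $s\in[\Lambda]$, let $W_s=[(s-1)A,(s+1)A]$. For a leaf $z$, let $\Pi_z(\sigma,s)$ consist of the classes that occupy $z$ at station $\sigma$ for a total time of at least $1/8$ during $W_s$. By Lemma 11, this list has at most $2A/(1/8)=16A$ classes. So $\Pi_z$ is a $16A$-plan with $\Lambda$ supersteps.

**Bad visits.** Call a visit *bad* if at least one of the following holds:

(a) its job completes after time $T$;

(b) its duration exceeds $A$;

(c) its exposure is at least $1/8$.

Choose a job and a layer uniformly at random, and apply Markov's inequality to each event.

- Event (a) has probability at most $C_{\mathrm{avg}}/T\le1/64$.
- The durations of the visits of job $j$ sum to at most $C_j$, so the expected duration is at most $C_{\mathrm{avg}}/\Lambda\le A/64$. Event (b) thus has probability at most $1/64$.
- By Lemma 12, event (c) has probability at most $8T/D=1/32$.

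A random visit is therefore bad with probability at most $1/16$. By Markov's inequality again, at least half of the jobs have at most $\Lambda/8$ bad visits. We call these jobs *clean*.

**Lemma 13.** *If the job $(R,z,\delta,y)$ is clean, then $\Pi_z$ nearly serves $R$.*

*Proof.* The job has a visit that is not bad, so it completes by time $T=A\Lambda$. Let its visit in layer $\lambda$ start at time $t_\lambda<T$, and set $s_\lambda=\lfloor t_\lambda/A\rfloor+1$. These supersteps lie in $[\Lambda]$ and are nondecreasing.

Suppose the visit in layer $\lambda$ is not bad, and let $f=f_\lambda(R)$. The visit lies within $W_{s_\lambda}$. By (3), the cores of its prompt operations cover time at least $1/4$. At each such time, the node of the current operation is $f$-full, because of that operation itself.

The exposure is less than $1/8$, so for a total time of at least $1/8$ this node is full but not topmost. At these times its parent $\nu(z,f,\delta)$ is $f$-full. This parent is an ancestor of $z$, so $z$ is $f$-occupied.

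Hence $f\in\Pi_z(\sigma_\lambda(R),s_\lambda)$, and layer $\lambda$ is matched. This holds for at least $7\Lambda/8$ layers. ∎

By averaging, there is a leaf $z$ such that at least half of the jobs with this leaf are clean. Every route has the same number of jobs with leaf $z$, so at least half of the routes have a clean one. By Lemma 13, the plan $\Pi_z$ nearly serves at least half of the routes. The planning instance is thus not $16A$-slow, which completes the proof of Lemma 9. ∎

## D Proofs for Section 5

Given a graph $G$ and an integer $A\ge2$, apply Lemma 8 with $\ell=16A$, and then Lemma 9. This produces a flow shop instance $I$ with $q=2^{16}A$ and $\Lambda=A^{O(1)}$. For some constant $\kappa\ge1$, both the running time and $N$ are at most
$$|G|^{O(\log A)}\cdot2^{A^\kappa}.$$
If $G$ is 3-colourable, then $\mathrm{OPT}(I)\le4\,\mathit{lb}$. If $G$ is $\eta$-far, every schedule of $I$ has $C_{\mathrm{avg}}>A\cdot \mathit{lb}/64$. Below, $\mathit{lb}$ always refers to $I$.

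### D.1 Proof of Theorem 4

Pass to the instance $I^+$, whose processing times are all positive. By Proposition 3:

- if $G$ is 3-colourable, some schedule of $I^+$ has $C_{\mathrm{avg}}\le C_{\max}\le5N\cdot \mathit{lb}$;
- if $G$ is $\eta$-far, every schedule of $I^+$ has $C_{\max}\ge C_{\mathrm{avg}}>AN\cdot \mathit{lb}/64$.

An approximation with ratio at most $A/320$, for either objective, thus distinguishes the two cases. For a constant $A\ge320\alpha$, the reduction runs in polynomial time. ∎

### D.2 Proof of Theorem 5

Choose $A=\lfloor(\log|G|)^{1/\kappa}\rfloor$. The reduction then runs in time $|G|^{O(\log\log|G|)}$, and $\log N\le(\log|G|)^2$ for large $G$. With $\gamma=1/(3\kappa)$, we have $(\log N)^\gamma\le A/320$ for large $G$.

A polynomial-time $(\log N)^\gamma$-approximation, applied to $I^+$, would therefore distinguish 3-colourable graphs from $\eta$-far ones in time $|G|^{O(\log\log|G|)}$. This would imply $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. ∎

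### D.3 Proof of Theorem 6

Let $A$ be a constant, so that the reduction runs in polynomial time. The value $B=\mathit{lb}=\Lambda(16A)^q$ depends only on $A$ and tends to infinity with it. Moreover,
$$\log B=2^{16}A\log(16A)+\log\Lambda=\Theta(A\log A),$$
so $A=\Omega(\log B/\log\log B)$. The two cases for $I$ are therefore those of the theorem, for a suitable absolute constant $c>0$. ∎
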